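\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\let\eps\varepsilon
\renewcommand{\d}{{\mathrm d}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\begin{document}

\title[Irrationality of $\zeta_7(3)$]{Two readings of a Loewner matrix\\ and the irrationality of $\zeta_7(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the $7$-adic zeta value $\zeta_7(3)$ is irrational; in fact, $1$ and the three $7$-adic Hurwitz zeta values that make it up are linearly independent over~$\Q$. The method also lowers the bounds for the irrationality exponents of $\zeta_3(3)$ and $\zeta_2(5)$ to $8.1$ and $5.63$, from about $22$ and $20$.
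\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

This note is devoted to the following statement.

\begin{theorem}
\label{main}
The $7$-adic zeta value $\zeta_7(3)$ is irrational.
\end{theorem}

Here $\zeta_p(s)=L_p(s,\omega^{1-s})$ is a value of the Kubota--Leopoldt $L$-function, and $\omega$ is the Teichm\"uller character. For an integer $s\ge2$ and $x\in\Q_p\setminus\Z_p$, consider the Volkenborn integral
$$
Z(s,x)=\frac1{s-1}\int_{\Z_p}\frac{\d t}{(t+x)^{s-1}},
$$
which is the $p$-adic Hurwitz zeta value in the normalisation $\omega(x)^{1-s}\zeta_p(s,x)$. Then (see \cite[Section~2]{LSZ})
\begin{equation}
\zeta_p(s)=p^{-s}\sum_{a=1}^{p-1}Z(s,a/p).
\label{eq:zeta}
\end{equation}
The irrationality exponent $\mu(\xi)$ of $\xi\in\Q_p$ is the supremum of those $\mu$ for which $0<|\xi-A/B|_p<\max\{|A|,|B|\}^{-\mu}$ holds for infinitely many fractions $A/B$.

One expects $\zeta_p(s)$ to be irrational for every prime $p$ and every odd $s\ge3$. F.~Calegari \cite{Ca05} established this for $\zeta_2(3)$ and $\zeta_3(3)$ in 2005, and F.~Beukers \cite{Be08} found another proof. The case of $\zeta_2(5)$ is due to Calegari, V.~Dimitrov and Y.~Tang \cite{CDT}, with a second proof by L.~Lai, J.~Sprang and W.~Zudilin \cite{LSZ}. For $p\ge5$, the results we know of in the literature do not identify an irrational value: Lai, C.~Lupu and Sprang \cite{LLS} show that $\zeta_p(s)$ is irrational for some odd $s$ in the range $3\le s\le p+p/\log p+5$. Pad\'e approximations give access to single Hurwitz values such as $Z(3,1/p)$ \cite{Be08,KP}, but for $p\ge5$ the sum \eqref{eq:zeta} involves several different ones. We treat all their linear combinations at once.

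\begin{theorem}
\label{indep}
Let $p\in\{3,5,7\}$, and put $\mu_3=8.1$, $\mu_5=12.3$, $\mu_7=104.3$. Then
$$
\biggl|u_0+\sum_{a=1}^{(p-1)/2}u_aZ(3,a/p)\biggr|_p>H^{-\mu_p}
$$
for all integers $u_0,\dots,u_{(p-1)/2}$ with $H=\max_a|u_a|$ sufficiently large. In particular, the $7$-adic numbers
$$
1,\quad Z(3,1/7),\quad Z(3,2/7),\quad Z(3,3/7)
$$
are linearly independent over $\Q$.
\end{theorem}

Since $Z(3,1-x)=Z(3,x)$, Theorem~\ref{main} follows from Theorem~\ref{indep} and~\eqref{eq:zeta}. Another consequence is $\mu(\zeta_3(3))\le8.1$, and a variant of the construction leads to our last result.

\begin{theorem}
\label{five}
We have $\mu(\zeta_2(5))\le5.63$.
\end{theorem}

For comparison, the bounds recorded in \cite{LSZ} are
$$
\mu(\zeta_3(3))\le22.281447\dots
\quad\text{and}\quad
\mu(\zeta_2(5))\le20.342651\dots;
$$
an estimate of about the same size as the latter is given in~\cite{CDT}.

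We work with a Loewner matrix, that is, a matrix of divided differences. In another basis it is a Hankel matrix, so the proof belongs to the determinantal approach of~\cite{Zu17}, which Fauzan \cite{Fa26} recently combined with prime-by-prime estimates to treat the real number $\zeta(5)$. Allowing total multiplicity four at each node, while parity removes the unwanted zeta values, is an idea from~\cite{LSZ}; nested ranges of nodes are familiar from~\cite{Zu04}. The saving that lets us reach $p=7$ is that, for many primes $\ell$, the part of the matrix contributed by a node and not integral at $\ell$ has rank one.

The plan is as follows. Section~\ref{prel} collects the $p$-adic preliminaries. In Section~\ref{first} we introduce the matrix and read it through a $p$-adic analytic function, which shows that its minors are small. Section~\ref{rank} supplies a nonzero minor of almost full size. In Section~\ref{second} we read the same matrix through finite harmonic sums and bound the denominators. The theorems are proved in Section~\ref{fin}.

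\section{Prelude: $p$-adic lemmata}
\label{prel}

We only integrate power series $f(t)$ over $\Q_p$ whose coefficients tend to zero. On these, the Volkenborn integral is the continuous linear functional sending $t^j$ to the Bernoulli number $B_j$. Its norm is at most $p$, and
\begin{equation}
\begin{gathered}
\int_{\Z_p}\bigl(f(t+1)-f(t)\bigr)\,\d t=f'(0),
\qquad
\int_{\Z_p}f(-1-t)\,\d t=\int_{\Z_p}f(t)\,\d t,
\\
\int_{\Z_p}\binom tk\,\d t=\frac{(-1)^k}{k+1};
\end{gathered}
\label{eq:volk}
\end{equation}
see \cite[Chapter~5, Section~5]{Ro00}. Consequently,
\begin{equation}
Z(s,x)-Z(s,x+1)=x^{-s}
\quad\text{and}\quad
Z(s,1-x)=(-1)^{s-1}Z(s,x).
\label{eq:hur}
\end{equation}

Until the proof of Theorem~\ref{five}, $p$ is a fixed odd prime and $w\colon\Z\to\Z$ is an even $p$-periodic function with $w(0)=0$. Set
$$
\xi_w=\sum_{a=1}^{p-1}w(a)Z(3,a/p)
\quad\text{and}\quad
R(y)=\sum_{a=1}^{p-1}\frac{w(a)}{y+a/p}.
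$$

\begin{lemma}
\label{lem:F}
Let $c_j=\sum_{a=1}^{p-1}w(a)Z(j+1,a/p)$ and $F(y)=\sum_{j\ge1}c_jy^j$. Then $|c_j|_p\le jp^{1-j}$,
$$
F(y)=\xi_wy^2+O(y^4),
\quad\text{and}\quad
F(y+1)-F(y)=-R(y)\quad\text{for}\; y\in\Z_p.
$$
\end{lemma}

\begin{proof}
The coefficients of the series $(t+a/p)^{-j}$ lie in $p^j\Z_p$ and $|1/j|_p\le j$, whence the bound. As $w$ is even, the reflection in \eqref{eq:hur} gives $c_j=0$ for odd~$j$. This proves the second claim and allows us to write
$$
F(y)=\sum_{j\ge1}c_j(-y)^j
=-\sum_{a=1}^{p-1}w(a)\int_{\Z_p}\log\biggl(1+\frac y{t+a/p}\biggr)\d t.
$$
The integrand equals $g(t+y)-g(t)$, where $g(t)=\log(1+pt/a)$. By the first formula in \eqref{eq:volk}, replacing $y$ with $y+1$ adds $g'(y)=1/(y+a/p)$ to the integral.
\end{proof}

Up to an additive constant, $F$ is a combination of shifts of Diamond's $p$-adic digamma function. Divided differences do not see that constant.

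The next estimate is standard in the theory of completely continuous $p$-adic operators~\cite{Se62}.

\begin{lemma}
\label{lem:minor}
Let $A=(a_{kl})_{k,l\ge0}$ satisfy $|a_{kl}|_p\le c\rho^{k+l}$ with $0<\rho<1$. If the matrices $U$ and $V$ have entries in $\Z_p$, then every minor of order $t$ of $UAV$ has absolute value at most $c^t\rho^{t(t-1)}$.
\end{lemma}

\begin{proof}
Any $t$ distinct nonnegative integers have sum at least $t(t-1)/2$, so the bound holds for the minors of $A$. The Cauchy--Binet formula carries it over to $UAV$.
\end{proof}

Let $D_k$ be the least common multiple of $1,\dots,k$, with $D_0=1$. We will need the classical fact that
\begin{equation}
D_k\cdot\frac{\d}{\d y}\binom yk\in\Z\quad\text{for}\; y\in\Z
\label{eq:iv}
\end{equation}
(see, for example, \cite[Lemma~3]{Zu14}), together with the elementary bounds
\begin{equation}
|1/D_k|_p\le k+1
\quad\text{and}\quad
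|k!|_p\le p(k+1)p^{-k/(p-1)}.
\label{eq:fact}
\end{equation}

\section{First reading: an analytic kernel}
\label{first}

Let $n$ be a large integer. We call the integers $m$ with $|m|\le4n$ \emph{nodes} and give them the multiplicities
$$
e(m)=\begin{cases}
2&\text{if $|m|\le3n$},\\
1&\text{if $3n<|m|\le4n$},
\end{cases}
\qquad\text{so that}\quad
h=\sum_me(m)=14n+2.
$$
For a parameter $u$, define the power series
\begin{equation}
f_m(\eps)=u\eps^2-\sgn(m)\sum_\nu\frac{w(\nu)}{\eps+\nu/p},
\label{eq:fm}
\end{equation}
where $\nu$ runs over the integers strictly between $0$ and $pm$. Whatever $u$ is,
\begin{equation}
f_{m+1}(\eps)-f_m(\eps)=-R(m+\eps).
\label{eq:diff}
\end{equation}
For two nodes $m,m'$, the quotient
$$
K_{m,m'}(\eps,\eta)=\frac{f_m(\eps)-f_{m'}(\eta)}{m-m'+\eps-\eta}
$$
is a power series in $\eps$ and $\eta$, also when $m=m'$. Our matrix $M(u,w)$ has size $h\times h$. Its rows and columns are indexed by the pairs $(m,i)$ with $0\le i<e(m)$, and its entry in position $(m,i)$, $(m',j)$ is the coefficient of $\eps^i\eta^j$ in $K_{m,m'}$.

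The entries depend only on the series $f_m$ modulo $\eps^4$. The term $u\eps^2$ contributes $u(\eps+\eta)$ to $K_{m,m}$ and nothing to the entries with $m\ne m'$. Hence
\begin{equation}
M(u,w)=M(\xi_w,w)+(u-\xi_w)B,
\label{eq:pert}
\end{equation}
where $B$ is a matrix of zeroes and ones.

Below, all $o$- and $O$-terms refer to $n\to\infty$ and are uniform in $u$, $w$ and the choice of minor. Put
$$
\gamma=\frac{p\log p}{p-1}.
$$

\begin{proposition}
\label{prop:small}
Suppose that $|u-\xi_w|_p\le e^{-V}$ for some $V>0$. Then every minor $\Delta$ of order $r$ of $M(u,w)$ satisfies
$$
\log|\Delta|_p\le-Vr+\frac{V^2}{4\gamma}+o(n^2).
$$
\end{proposition}

\begin{proof}
First take $u=\xi_w$. Lemma~\ref{lem:F} and \eqref{eq:diff} show that $f_m(\eps)\equiv F(m+\eps)$ modulo $\eps^4$. The entries of $M(\xi_w,w)$ are therefore Taylor coefficients, at pairs of nodes, of the single kernel
$$
\frac{F(y)-F(z)}{y-z}=\sum_{i,j\ge0}c_{i+j+1}y^iz^j.
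$$
Substitute $y^i=\sum_{k\le i}S(i,k)\,k!\binom yk$, where the Stirling numbers $S(i,k)$ are integers, and do the same for $z^j$. This gives $M(\xi_w,w)=UAU^{\mathsf T}$, where the $k$th column of $U$ lists the values of $D_k\binom yk$ at the nodes and of its derivative at the double nodes, and
$$
a_{kl}=\frac{k!\,l!}{D_kD_l}\sum_{i\ge k,\ j\ge l}c_{i+j+1}S(i,k)S(j,l).
$$
The matrix $U$ is integral by \eqref{eq:iv}. By Lemma~\ref{lem:F} and \eqref{eq:fact}, for each $\rho$ with $e^{-\gamma}<\rho<1$ we have $|a_{kl}|_p\le c\rho^{k+l}$, where $c$ depends only on $p$ and $\rho$. Lemma~\ref{lem:minor} now bounds the minors of order $t\le h$ of $M(\xi_w,w)$ by $\exp(-\gamma t^2+o(n^2))$.

For general $u$, expand $\Delta$ according to \eqref{eq:pert}. Each term is an integer times $(u-\xi_w)^{r-t}$ times a minor of order $t$ of $M(\xi_w,w)$, for some $0\le t\le r$. It remains to note that $\gamma t^2+V(r-t)\ge Vr-V^2/(4\gamma)$.
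\end{proof}

\section{Interlude: the rank}
\label{rank}

A rational function that interpolates a solution of \eqref{eq:diff} too well has to solve the equation itself. This is a zero estimate of a classical kind; for related arguments with Hankel matrices, see \cite[Section~5]{FLSZ} and~\cite{Da26}.

\begin{proposition}
\label{prop:rank}
If $u\in\Z$ and $w\ne0$, then the rank of $M(u,w)$ is at least $h-p-2$.
\end{proposition}

\begin{proof}
Let $\Omega(y)=\prod_m(y-m)^{e(m)}$. Identify a vector $(v_{m,j})\in\Q^h$ with the rational function
$$
g(y)=\sum_{m,j}\frac{v_{m,j}}{(y-m)^{j+1}}=\frac{Q(y)}{\Omega(y)},
\qquad\deg Q<h.
$$
If the kernel of $M(u,w)$ has dimension $d\ge1$, then it contains a vector with $Q\ne0$ and $\deg Q\le h-d$. For this vector, let $P(y)/\Omega(y)$ be the sum, over all nodes $m$, of the principal parts of $g(y)f_m(y-m)$ at $y=m$. Thus $\deg P<h$.

The $(m,i)$th coordinate of the image of our vector is the coefficient of $\eps^i$ in
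$$
\sum_{m'}\Res_{\eta=0}\,g(m'+\eta)K_{m,m'}(\eps,\eta)
=g(m+\eps)f_m(\eps)-\frac{P(m+\eps)}{\Omega(m+\eps)}.
$$
To obtain this equality, expand $1/(y-m'-\eta)$ in powers of $\eta$, where $y=m+\eps$. For any Laurent series $G$ at $m'$, the residue of $G(m'+\eta)/(y-m'-\eta)$ is then the principal part of $G$ evaluated at~$y$. As the image is zero, we find that
$$
Q(m+\eps)f_m(\eps)-P(m+\eps)=O(\eps^{2e(m)})
$$
at every node. In view of \eqref{eq:diff}, the polynomial
$$
\bigl(P(y+1)Q(y)-P(y)Q(y+1)+R(y)Q(y)Q(y+1)\bigr)\prod_{a=1}^{p-1}(y+a/p)
$$
vanishes to order at least $2\min\{e(m),e(m+1)\}$ at $y=m$ whenever $m$ and $m+1$ are nodes. These orders add up to $2h-4$, while the degree is at most $2h-d+p-2$.

If $d\ge p+3$, the polynomial is therefore zero, which means that
$$
R(y)=\frac{P(y)}{Q(y)}-\frac{P(y+1)}{Q(y+1)}.
$$
The residues of the right-hand side sum to zero over each class $-a/p+\Z$, whereas those of the left-hand side sum to $w(a)$. This contradicts $w\ne0$.
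\end{proof}

\section{Second reading: harmonic sums}
\label{second}

From now on $u$ is an integer, and we use the finite sums \eqref{eq:fm} directly. For $\kappa>1$ and $b>0$, let
\begin{equation}
I(\kappa,b)=\int_{-b}^b\max\{\kappa|x|,4+|x|\}\,\d x
=\begin{cases}
\kappa b^2+\dfrac{16}{\kappa-1}&\text{if $(\kappa-1)b\ge4$},\\[6pt]
8b+b^2&\text{otherwise},
\end{cases}
\label{eq:I}
\end{equation}
and put
\begin{equation}
C=2\bigl(I(p,4)+I(p,3)+I(p/2,3)\bigr).
\label{eq:C}
\end{equation}
To each node we attach the two thresholds
$$
\lambda_1(m)=\max\{p|m|,\,4n+|m|\},
\qquad
\lambda_2(m)=\max\{p|m|/2,\,4n+|m|\}.
$$

\begin{lemma}
\label{lem:local}
Let $\ell\ne p$ be a prime with $\ell^2>4pn$. Then every minor $\Delta$ of $M(u,w)$ satisfies $\ord_\ell\Delta\ge-2N_\ell$, where
\begin{align*}
N_\ell&=\#\{|m|\le4n:\ell\le\lambda_1(m)\}
+\#\{|m|\le3n:\ell\le\lambda_1(m)\}
\\ &\qquad
+\#\{|m|\le3n:\ell\le\lambda_2(m)\}.
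\end{align*}
\end{lemma}

\begin{proof}
No integer $\nu$ in \eqref{eq:fm}, and no difference of two distinct nodes, is divisible by $\ell^2$. Call a node \emph{isolated} if no other node is congruent to it modulo~$\ell$; this is the case when $\ell>4n+|m|$. We sort the nodes into three types and assign to each node an operator $T_m$ on power series.

\smallskip
\emph{Type I}: $\ell>\lambda_1(m)$. The node is isolated and no $\nu$ in \eqref{eq:fm} is divisible by $\ell$, so that $f_m\in\Z_\ell[[\eps]]$. Let $T_m$ be the identity.

\smallskip
\emph{Type II}: $e(m)=2$ and $\lambda_2(m)<\ell\le\lambda_1(m)$. The node is isolated and $\ell<p|m|<2\ell$. Exactly one $\nu$ is divisible by $\ell$, hence
\begin{equation}
f_m(\eps)\in\frac\beta{\eps+\alpha}+\Z_\ell[[\eps]]
\quad\text{with}\quad
\alpha=\pm\frac\ell p,\quad\beta\in\Z.
\label{eq:one}
\end{equation}
Let $T_m$ be multiplication by $\eps+\alpha$.

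\smallskip
\emph{Type III}: all the remaining nodes. Here $\ell f_m(\ell\eps)\in\Z_\ell[[\eps]]$, and we let $T_m$ send $g(\eps)$ to $\ell g(\ell\eps)$.

\smallskip
In each case $T_m$ maps both $\Z_\ell[[\eps]]$ and $f_m\Z_\ell[[\eps]]$ into $\Z_\ell[[\eps]]$. It induces an operator on series modulo $\eps^{e(m)}$, whose determinant has $\ell$-adic order $0$ for type~I and $2$ for type~II. For type~III the order is $1$ if $e(m)=1$ and $3$ if $e(m)=2$. The block diagonal matrix $T$ formed from these operators thus has entries in $\Z_\ell$, and $\ord_\ell\det T=N_\ell$.

We claim that $M'=TM(u,w)T^{\mathsf T}$ has entries in $\Z_\ell$. These entries are coefficients of the series obtained from $K_{m,m'}$ by applying $T_m$ in $\eps$ and $T_{m'}$ in~$\eta$.

If $m\not\equiv m'\pmod\ell$, then $m-m'+\eps-\eta$ is invertible in $\Z_\ell[[\eps,\eta]]$, and the mapping properties above give the claim. If $m\equiv m'\pmod\ell$ and both nodes are of type~III, the resulting series is
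$$
\ell^2K_{m,m'}(\ell\eps,\ell\eta)
=\frac{\ell f_m(\ell\eps)-\ell f_{m'}(\ell\eta)}{(m-m')/\ell+\eps-\eta}.
$$
For $m\ne m'$ its denominator is invertible, and for $m=m'$ it is the divided difference of an integral series.

As nodes of types I and~II are isolated, only their diagonal blocks are left. Type~I is clear. For type~II, inclusion \eqref{eq:one} yields
$$
K_{m,m}(\eps,\eta)\in-\frac\beta{(\eps+\alpha)(\eta+\alpha)}+\Z_\ell[[\eps,\eta]],
$$
which becomes integral on multiplication by $(\eps+\alpha)(\eta+\alpha)$. The claim is proved.

By Jacobi's identity, a minor of $T^{-1}$ is, up to sign, a minor of $T$ divided by $\det T$, so its order is at least $-N_\ell$. The lemma follows from the Cauchy--Binet formula for $M(u,w)=T^{-1}M'(T^{-1})^{\mathsf T}$.
\end{proof}

\begin{proposition}
\label{prop:den}
Let $H\ge1$ be an upper bound for $|u|$ and all $|w(a)|$. Then every nonzero minor $\Delta$ of order $r$ of $M(u,w)$ satisfies
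$$
\log|\Delta|_p\ge-r\log H-Cn^2-o(n^2).
$$
\end{proposition}

\begin{proof}
By the product formula, it suffices to bound $\Delta$ from above at the places other than~$p$.

The coefficients of $f_m$ up to $\eps^3$ are $O(H\log n)$ in the usual absolute value. So are the entries of the matrix, because distinct nodes are at least $1$ apart. Hence $\log|\Delta|\le r\log H+O(n\log n)$.

For any prime $\ell\ne p$, the entries have $\ell$-adic absolute value at most $(4pn)^4$. The primes with $\ell^2\le4pn$ therefore contribute at most $O(n^{3/2}\log n)$ to $\sum_\ell\log|\Delta|_\ell$.

For the other primes we use Lemma~\ref{lem:local}. In terms of Chebyshev's function $\vartheta(x)=\sum_{\ell\le x}\log\ell$, their contribution is at most
$$
2\sum_{|m|\le4n}\vartheta(\lambda_1(m))
+2\sum_{|m|\le3n}\bigl(\vartheta(\lambda_1(m))+\vartheta(\lambda_2(m))\bigr).
$$
All the thresholds lie between $4n$ and $4pn$, so the prime number theorem gives $\vartheta(\lambda_j(m))=\lambda_j(m)+o(n)$ uniformly in $m$. The sums are then Riemann sums for the integrals in \eqref{eq:C}, and their total is $Cn^2+o(n^2)$.
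\end{proof}

\section{Finale: proofs of the theorems and closing comments}
\label{fin}

\begin{proof}[Proof of Theorems~\textup{\ref{main}} and~\textup{\ref{indep}}]
Let $\theta=C/(14^2\gamma)$. Formulas \eqref{eq:I} and \eqref{eq:C} give the following values.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
p&C&14^2\gamma&1/(1-\sqrt\theta)\\
\hline
3&248&322.992\dots&8.08\dots\\
5&997/3=332.333\dots&394.312\dots&12.20\dots\\
7&6547/15=436.466\dots&444.964\dots&104.21\dots
\end{array}
$$
For instance, when $p=7$ we have
$$
C=2\bigl((112+\tfrac83)+(63+\tfrac83)+(\tfrac{63}2+\tfrac{32}5)\bigr)
\quad\text{and}\quad
14^2\gamma=\tfrac{686}3\log7.
$$
In all three cases $\theta<1$ and $(1-\sqrt\theta)\mu_p>1$.

Suppose that the inequality of Theorem~\ref{indep} fails for arbitrarily large $H$. For such a vector of integers, put $u=-2u_0$ and $w(a)=w(p-a)=u_a$ for $1\le a\le(p-1)/2$. Then $|u-\xi_w|_p\le H^{-\mu_p}$. Moreover $w\ne0$, since a nonzero integer $u_0$ has $|u_0|_p\ge1/|u_0|$.

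Let $n$ be the largest integer for which $V=2\sqrt{\gamma C}\,n$ does not exceed $\mu_p\log H$. Proposition~\ref{prop:rank} provides a nonzero minor of order $r=14n+O(1)$. Comparing Propositions~\ref{prop:small} and~\ref{prop:den}, and using $V^2/(4\gamma)=Cn^2$, we obtain
$$
r\log(2H)\ge Vr-2Cn^2-o(n^2).
$$
Division by $r$ leads to
\begin{equation}
\log H\ge V-\frac{2Cn}{14}-o(n)=\bigl(1-\sqrt\theta-o(1)\bigr)V.
\label{eq:end}
\end{equation}
Since $V=\mu_p\log H+O(1)$, this is impossible for large $H$.

A nontrivial linear relation would have multiples of arbitrarily large height, so the linear independence follows. Finally,
$$
7^3\zeta_7(3)=2\bigl(Z(3,1/7)+Z(3,2/7)+Z(3,3/7)\bigr)
$$
by \eqref{eq:zeta} and \eqref{eq:hur}, and this number is irrational.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{five}}]
Take $p=2$ and integers $u$ and $v\ne0$. The nodes are now the integers $|m|\le n$, all double, so that $h=4n+2$. Replace $F$, $R$ and $f_m$ with
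\begin{gather*}
F(y)=v\bigl(Z(3,\tfrac12+y)-Z(3,\tfrac12)\bigr),
\qquad
R(y)=\frac v{(y+\frac12)^3},
\\
f_m(\eps)=u\eps^2-\sgn(m)\sum_\nu\frac v{(\eps+\nu/2)^3},
\end{gather*}
where $\nu$ runs over the odd integers between $0$ and $2m$. By \eqref{eq:zeta} and \eqref{eq:hur}, $F$ is even, $F(y+1)-F(y)=-R(y)$, and $F(y)=\xi y^2+O(y^4)$ with
$$
\xi=6vZ(5,\tfrac12)=192v\zeta_2(5).
$$
Form the matrix $M(u,v)$ as before; the analogues of \eqref{eq:diff} and \eqref{eq:pert} hold. We go through the three propositions in turn.

\smallskip
\emph{The $2$-adic size.} The kernel now factorises under the integral sign:
$$
\frac{F(y)-F(z)}{y-z}
=\frac v2\int_{\Z_2}\frac{\partial}{\partial t}\,\frac1{(t+\frac12+y)(t+\frac12+z)}\,\d t.
$$
The geometric series, the Stirling numbers and Vandermonde's convolution give
$$
\frac1{t+\frac12+y}=\sum_{i,k\ge0}b_{i+k}\binom ti\binom yk,
\quad\text{where}\; |b_j|_2\le2^{-j}|j!|_2.
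$$
Put $g_{ij}=\int_{\Z_2}\bigl(\binom ti\binom tj\bigr)'\d t$. The product $\binom ti\binom tj$ is an integer-valued polynomial of degree $i+j$, so \eqref{eq:iv} and the last formula in \eqref{eq:volk} imply that $|g_{ij}|_2\le(i+j)^2$. Let $E_i$ be the power of $2$ with $(i+1)^2\le E_i<2(i+1)^2$. With $U$ formed as in Proposition~\ref{prop:small}, we get
$$
M(\xi,v)=\frac v2\,UAGA^{\mathsf T}U^{\mathsf T},
\quad\text{where}\;
A=\biggl(\frac{b_{i+k}}{D_kE_i}\biggr)_{k,i},\quad G=(E_iE_jg_{ij})_{i,j}.
$$
The matrix $G$ has entries in $\Z_2$, and by \eqref{eq:fact} the matrix $A$ satisfies the hypothesis of Lemma~\ref{lem:minor} for every $\rho\in(\frac14,1)$. Apply that lemma to $UAG$ and to $A^{\mathsf T}U^{\mathsf T}$, and then the Cauchy--Binet formula to their product. The minors of order $t$ of $M(\xi,v)$ are thereby at most $\exp(-4t^2\log2+o(n^2))$, so Proposition~\ref{prop:small} holds with $\gamma=4\log2$.

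\smallskip
\emph{The rank.} In the proof of Proposition~\ref{prop:rank}, clear the denominator of $R$ with $(y+\frac12)^3$. The polynomial obtained has $2h-4$ zeroes and degree at most $2h-d+2$. A rational function with exactly one finite pole is not of the form $g(y)-g(y+1)$ with $g$ rational, hence $d\le6$.

\smallskip
\emph{The denominators.} Let $\ell$ be an odd prime with $\ell^2>2n$. The series $\ell^3f_m(\ell\eps)$ is always $\ell$-integral, and $f_m$ itself is $\ell$-integral when $|m|<\ell/2$. Let $T_m$ send $g(\eps)$ to $\ell^{\tau(m)}g(\ell\eps)$ with an integer $\tau(m)\ge0$; its determinant has order $2\tau(m)+1$. If $|m|,|m'|<\ell/2$, then $K_{m,m'}$ is already integral. Otherwise, as in Lemma~\ref{lem:local}, it becomes integral provided that
$$
\tau(m)+\tau(m')\ge\begin{cases}
4&\text{if $m\equiv m'\pmod\ell$},\\
3&\text{if $m\not\equiv m'\pmod\ell$}.
\end{cases}
$$
For $\ell\le n$ take $\tau(m)=2$ throughout, so that $\ord_\ell\det T=5(2n+1)$. For $n<\ell\le2n$ take
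$$
\tau(m)=\begin{cases}
3&\text{if $|m|>\ell/2$},\\
1&\text{if $\ell-n\le|m|<\ell/2$},\\
0&\text{if $|m|<\ell-n$}.
\end{cases}
$$
The nodes in the last range are isolated, so the conditions are met. Each of the first two ranges contains $2n-\ell+1$ nodes, whence $\ord_\ell\det T=10(2n-\ell+1)$. For $\ell>2n$ the matrix is $\ell$-integral. The real place and the small primes are handled as before, and Proposition~\ref{prop:den} holds with $C=2(10+5)=30$.

\smallskip
The argument leading to \eqref{eq:end} now applies with $14$ replaced by $4$ and with $\theta=30/(64\log2)$. It shows that $\mu(\zeta_2(5))\le1/(1-\sqrt\theta)=5.629\dots$\,.
\end{proof}

\begin{remark}
Both the rank-one saving and the two ranges of nodes are needed in our proof for $p=7$. If the nodes of type~II were treated as type~III, the constant $C$ would rise to $492$, against the gain $444.96\dots$\,. If all the nodes $|m|\le4n$ were double, the two constants would be $583.46\dots$ and $581.17\dots$, again in the wrong order.
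\end{remark}

The construction does not reach larger primes. The cost $C$ grows linearly in $p$, while the gain $14^2\gamma$ grows like $\log p$; for $p=11$ they are already $662.5\dots$ and $516.9\dots$\,. The linear growth is caused by the primes $\ell$ up to $p|m|$ in the harmonic sums \eqref{eq:fm}, and it would be interesting to find a version of the matrix that is integral at most of them.

\begin{thebibliography}{99}

\bibitem{Be08}
F.~Beukers, \emph{Irrationality of some $p$-adic $L$-values}, Acta Math. Sin. (Engl. Ser.) \textbf{24} (2008), 663--686.

\bibitem{Ca05}
F.~Calegari, \emph{Irrationality of certain $p$-adic periods for small $p$}, Int. Math. Res. Not. (2005), no.~20, 1235--1249.

\bibitem{CDT}
F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{Arithmetic holonomy bounds and effective Diophantine approximation}, preprint arXiv:2510.04156 (2025).

\bibitem{Da26}
M.~Davidson, \emph{The irrationality of $\zeta(5)$ and finite windows of odd zeta values}, preprint arXiv:2612.06858 (2026).

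\bibitem{Fa26}
Fauzan, preprint on the irrationality of $\zeta(5)$, posted on 17 September 2026; see the account in \cite[Section~1]{FLSZ}.

\bibitem{FLSZ}
S.~Fischler, L.~Lai, J.~Sprang and W.~Zudilin, \emph{Many more odd zeta values are irrational}, preprint arXiv:2611.16156 (2026).

\bibitem{KP}
M.~Kawashima and A.~Po\"els, \emph{A linear independence criterion for $p$-adic Hurwitz zeta values at odd integers}, preprint arXiv:2610.15525 (2026).

\bibitem{LLS}
L.~Lai, C.~Lupu and J.~Sprang, \emph{On the irrationality of certain $p$-adic zeta values}, preprint arXiv:2505.23088 (2025).

\bibitem{LSZ}
L.~Lai, J.~Sprang and W.~Zudilin, \emph{A note on the irrationality of $\zeta_2(5)$}, preprint arXiv:2505.05005 (2025).

\bibitem{Ro00}
A.\,M.~Robert, \emph{A course in $p$-adic analysis}, Grad. Texts in Math. \textbf{198}, Springer, New York, 2000.

\bibitem{Se62}
J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

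\bibitem{Zu04}
W.~Zudilin, \emph{Arithmetic of linear forms involving odd zeta values}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 251--291.

\bibitem{Zu14}
W.~Zudilin, \emph{Two hypergeometric tales and a new irrationality measure of $\zeta(2)$}, Ann. Math. Qu\'ebec \textbf{38} (2014), 101--117.

\bibitem{Zu17}
W.~Zudilin, \emph{A determinantal approach to irrationality}, Constr. Approx. \textbf{45} (2017), 301--310.

\end{thebibliography}

\end{document}
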